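\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\title{Universality for the Simplex Method}
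\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The probabilistic analysis of the simplex method has relied on distributions that are symmetric or smooth. Are such assumptions needed? We prove that a shadow vertex algorithm takes polynomially many pivots whenever the constraints are independent and none of them is likely to pass very close to a given point. This extends the theorem of Spielman and Teng to bounded noise, to heavy-tailed noise, and to discrete noise with $O(\log n)$ random bits per entry. We show that $o(\log n)$ bits do not suffice for this algorithm. For random linear programs with i.i.d.\ sub-Weibull entries, including random signs, and a random objective, we obtain Borgwardt's Gaussian bound of $d^{3/2}$ pivots, up to logarithms. For Gaussian noise, our method lowers the smoothed shadow bound from $d^{11/4}\sigma^{-1/2}$ to $d^{5/4}\sigma^{-1/2}$, again up to logarithms.
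\end{abstract}

\section{Introduction}

Let $A$ be a $d\times n$ matrix with columns $a_1,\ldots,a_n$, let $b\in\R^n$, and let $h\in\Sph^{d-1}$. We are interested in the program
\begin{equation}\label{eq:LP}
    \max\bigl\{h^\top x:\ x\in\R^d,\ A^\top x\le b\bigr\}.
\end{equation}
Bakhshi, Ostrowski, and Tikhomirov \cite{BOT} and Abdalla, Vershynin, and Zou \cite{AVZ} showed that its optimal value is universal: for $b=\one$ and delocalized $h$, it has the same asymptotics for a wide class of matrices with independent entries. The model comes from the study of the simplex method, where the quantity of interest is the number of pivots. For Gaussian $A$, Borgwardt \cite{Bor} found that a shadow vertex path has expected length of order $d^{3/2}\sqrt{\log n}$ as $n\to\infty$. His argument depends on rotation invariance.

\begin{problem}[Average case]\label{prob:average}
Bound the number of pivots when $b=\one$ and the entries of $A$ are i.i.d.\ with a general law, for example random signs.
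\end{problem}

We approach Problem~\ref{prob:average} through a broader question. Spielman and Teng \cite{ST} proved that a simplex method takes $\mathrm{poly}(n,d,1/\sigma)$ expected pivots on any normalized program whose entries are perturbed by Gaussian noise of size $\sigma$. Dadush and Huiberts \cite{DH} treated Laplace noise and left bounded noise, such as the uniform distribution, as an open problem.

\begin{problem}[General noise]\label{prob:noise}
For which noise distributions does the shadow vertex method have polynomial smoothed complexity?
\end{problem}

Write $v_i=(a_i,b_i)$ for the $i$th constraint, $s_i(x)=b_i-a_i^\top x$ for its slack, and $\jb x=(1+\|x\|_2^2)^{1/2}$. Apart from independence, we need only the following assumption.

\begin{definition}[Small-ball condition]\label{def:smallball}
Random constraints $v_1,\ldots,v_n$ satisfy the small-ball condition with constant $\gamma\in(0,1]$ if
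\[
    \P\bigl\{|s_i(x)|\le\gamma\|v_i\|_2\jb x\bigr\}\le\frac1{4n}
    \qquad\text{for all }x\in\R^d\text{ and }i\in[n].
\]
\end{definition}

\begin{theorem}[Simplex method under general noise]\label{thm:main}
Suppose that the constraints are independent and satisfy the small-ball condition with constant $\gamma$. For every fixed $h$, Algorithm~\ref{alg:general} solves \eqref{eq:LP} exactly, or correctly reports that it is infeasible or unbounded. Its expected number of pivots is at most
\[
    Cnd^{13/4}\gamma^{-1/2}\log^2(n/\gamma),
\]
where $C$ is an absolute constant.
\end{theorem}

No density, moment bound, or nondegeneracy is assumed, and degenerate pivots are counted.

\begin{remark}[How much noise is needed]\label{rem:examples}
Let $v_i=\bar v_i+\sigma(\xi_{i1},\ldots,\xi_{i,d+1})$, where $\|\bar v_i\|_2\le1$, $0<\sigma\le1$, and the $\xi_{ij}$ are independent copies of $\xi$. Suppose that $\xi$ is uniform on $[-1,1]$, or on $q\ge8n$ equally spaced points from $-1$ to $1$. Then we may take $\gamma=\sigma/(16n(d+1))$. Indeed, $\|v_i\|_2\le2\sqrt{d+1}$, and some coordinate of $(x,1)$ has modulus at least $\jb x/\sqrt{d+1}$. Given the other entries, the event in Definition~\ref{def:smallball} confines the corresponding $\xi_{ij}$ to an interval of length $1/(4n)$. The same argument gives $\gamma=\sigma/\mathrm{poly}(n)$ if $\xi$ has a bounded density and a finite moment of some positive order.

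Thus $\log_2n+O(1)$ random bits per entry suffice. Conversely, Theorem~\ref{thm:lower} shows that noise with $q$ values can leave a shadow path of length $n^{c\log n/\log q}$, so $o(\log n)$ bits do not suffice for this pivot rule.
\end{remark}

\paragraph{Random constraints.}
Random signs violate the small-ball condition at points $x$ with arithmetic structure. We show that, for any nonconstant i.i.d.\ noise, such points are unlikely to be vertices unless they are close to sparse vectors. This gives a smoothed bound away from sparse vectors (Theorem~\ref{thm:iid}) and the following answer to Problem~\ref{prob:average}.

\begin{theorem}[Random linear programs]\label{thm:average}
Let $b=\one$, and let the entries of $A$ be independent copies of a centered unit-variance random variable $\xi$ with $\|\xi\|_{\psi_\alpha}<\infty$ for some $\alpha>0$. There is a constant $C$, depending only on the law of $\xi$, such that the following holds for $Cd\le n\le\exp(d^{1/C})$. In each of the two cases below, Algorithm~\ref{alg:random} solves \eqref{eq:LP} exactly on an event $\mathcal E$ of probability at least $1-C/n$, and its total number of pivots $\mathcal N$ satisfies the stated bound.
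\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item \textbf{Random objective.} If $h$ is uniform on $\Sph^{d-1}$ and independent of $A$, then $\E[\mathcal N\one_{\mathcal E}]\le d^{3/2}\log^Cn$.
\item \textbf{Fixed objective.} If $h$ is fixed and $\|h\|_\infty\le\log^{-C}n$, then $\E[\mathcal N\one_{\mathcal E}]\le d^{2}\log^Cn$.
\end{enumerate}
\end{theorem}

The method also improves the classical Gaussian case. Theorem~\ref{thm:gauss} bounds the smoothed shadow path by $Cd^{5/4}\sigma^{-1/2}\log^4(n/\sigma)$ for $\sigma\le d^{-1/2}$. At $\sigma=d^{-1/2}$, this has Borgwardt's exponent $3/2$.

\paragraph{Related work.}
The closest earlier work is that of Bach and Huiberts \cite{BH}. Improving on \cite{ST,Ver,DH,HLZ}, they obtain the bound $O(\sigma^{-1/2}d^{11/4}\log^{7/4}n+d^3\log^2n)$ for Gaussian noise, and they show that the exponent of $\sigma$ is optimal. They start the path at a random objective, as in \cite{DHa}, and show that most bases on it have large multipliers and large slacks. We adopt this scheme. Lemma~\ref{lem:multipliers} is a Gaussian version of the multiplier lemma of \cite{BBHK,BH}, and Proposition~\ref{prop:progress}(a) is a form of the trade-off between edge lengths and angles from \cite{HLZ,BH}. What we add is a slack estimate that needs no density, a count of the bases that does not depend on the scale of the vertices, and a structure theorem for the vertices under discrete noise. The count borrows an idea of Kitahara and Mizuno \cite{KM}. The slack estimate begins by conditioning on a basis, as in \cite{CS} and \cite[Lemma~3.7]{AVZ}.

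Kelner and Spielman \cite{KS} and Bach, Black, Huiberts, and Kafer \cite{BBHK} let the algorithm perturb $b$ by continuous noise, and their shadow bounds depend on the size of the feasible region. The sign-invariant model \cite{AKS} allows discrete data, but it reverses the inequalities at random, so its programs are usually infeasible when $n\gg d$. We are not aware of an earlier polynomial bound for shadow paths on $\{x:A^\top x\le\one\}$ when $A$ has random sign entries.

For condition numbers, the passage from Gaussian to discrete entries was made by Tao and Vu \cite{TV} and by Rudelson and Vershynin \cite{RV}. We follow their strategy of excluding structured vectors by a union bound, with random rounding as in \cite{Liv,Tik} and an inequality of Hal\'asz \cite{Hal}. Here the union bound must also absorb the $\binom nd$ choices of a basis, and we use the feasibility of the vertex to do so.

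\paragraph{Organization.}
Section~\ref{sec:algorithm} describes the algorithm and proves Theorem~\ref{thm:main}. Section~\ref{sec:applications} contains the results on i.i.d.\ noise, random linear programs, and Gaussian noise, followed by the lower bound. Open questions are in Section~\ref{sec:discussion}, and the probabilistic tools are in Appendix~\ref{sec:tools}.

\paragraph{Notation.}
Throughout, $n\ge d\ge3$. The columns of $A$ indexed by $B$ form the matrix $A_B$. We write $\Sigma_k$ for the set of vectors with at most $k$ nonzero coordinates, and $\cL(X,t)=\sup_u\P\{|X-u|\le t\}$ for the concentration function. The vector $Z\sim N(0,I_d)$ is independent of the constraints, and $w(\Omega)=\E\sup_{x\in\Omega}Z^\top x$ is the Gaussian width. We have $\|\xi\|_{\psi_\alpha}<\infty$ if $\E\exp(|\xi/t|^\alpha)\le2$ for some $t>0$. The letters $C,c$ denote positive constants whose values vary. In Sections~\ref{sec:iid} and~\ref{sec:average} and in the appendix, they may depend on the law of $\xi$.

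\section{Shadow vertex algorithm under anti-concentration}\label{sec:algorithm}

A \emph{basis} is a set $B$ of $d$ indices for which $A_B$ is invertible. Its point $x_B$ solves $A_B^\top x=b_B$, and its multipliers for an objective $z$ are $\lambda_B(z)=A_B^{-1}z$. It is \emph{optimal for $z$} if $x_B$ is feasible and $\lambda_B(z)\ge0$.

Given a basis optimal for $z$, the \emph{shadow path from $z$ toward $h$} increases $t$ from $0$ and maintains a basis optimal for $z+th$. When a multiplier is about to become negative, its constraint leaves the basis by a simplex pivot. We use the lexicographic ratio test, so no basis is repeated. The value $h^\top x$ never decreases, and the path ends at a basis optimal for $h$ or on an unbounded edge.

\begin{algorithm}[ht]
\caption{Shadow vertex method for a general program}\label{alg:general}
\begin{algorithmic}[1]
\STATE Draw $Z\sim N(0,I_d)$ and independent $\beta_1^\pm,\ldots,\beta_d^\pm$, uniform on $[1,2]$.
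\STATE Let $P_0=\{x:\pm x_j\le R\beta_j^\pm\text{ for all }j\}$, where $R\to\infty$ is symbolic, and let $P_i=P_{i-1}\cap\{s_i\ge0\}$.
\STATE Start at the vertex of $P_0$ that is optimal for $Z$.
\FOR{$i=1,\ldots,n$}
\STATE If $s_i<0$ at the current vertex, follow the shadow path in $P_{i-1}$ from $Z$ toward $-a_i$. On the first edge that reaches $\{s_i=0\}$, stop and let $i$ enter the basis. If there is no such edge, \textbf{return} ``infeasible''.
\ENDFOR
\STATE Follow the shadow path in $P_n$ from $Z$ toward $h$, ending at a basis $B$.
\STATE \textbf{return} $x_B$ if $\lambda_B(h)$ vanishes on the constraints of $P_0$, and ``unbounded'' otherwise.
\end{algorithmic}
\end{algorithm}

The loop is the constraint-by-constraint procedure of \cite{AKS}. Every comparison involving $R$ is between affine functions of $R$, so the symbolic run agrees with the run for all sufficiently large numerical values of $R$.

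Fix $h\in\Sph^{d-1}$, $T\in[0,\infty]$, a Borel set $\Omega\subset\R^d$, and $\Lambda>0$. Let $N=N(T,\Omega,\Lambda)$ count the bases $B$ such that
\[
    B\text{ is optimal for }Z+th\text{ for some real }t\in[0,T],
    \qquad x_B\in\Omega,
    \qquad \max_{j\in B}\|a_j\|_2\le\Lambda.
\]
Given a Borel function $g:\Omega\to(0,\infty)$, call such a basis \emph{separated} if $s_i(x_B)\ge g(x_B)$ for all $i\notin B$. Call a separated basis \emph{robust} if $\lambda_B(Z+th)\ge m(Z)\one$ for some real $t\in[0,T]$, where
\[
    m(z)=\frac1{2d\Lambda\ell(z)},
    \qquad
    \ell(z)=1+\frac1\Lambda\max_{i\in[n]}|a_i^\top z|\,\one_{\{\|a_i\|_2\le\Lambda\}}.
\]
Note that $\|\ell(Z)\|_{L^4}\le C\sqrt{\log n}$. Let $N^{\mathrm{sep}}$ and $M$ count the separated and the robust bases. A subscript $S\subset[n]$ refers to the program that keeps only the constraints in $S$.

\paragraph{Principles of the analysis.}
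\begin{enumerate}
\item \textbf{Large slacks:} A basis stays optimal when a nonbasic constraint is deleted. Hence bases with a small slack can be charged to the shadow paths of smaller programs.
\item \textbf{Large multipliers:} A small translation of $Z$ increases all multipliers of a basis at once.
\item \textbf{Progress:} Any two robust bases, adjacent or not, differ by a definite amount in objective value. Convexity then limits their number.
\end{enumerate}

\begin{definition}[Regularity]\label{def:regular}
Independent constraints are \emph{$g$-regular on $\Omega$} if there are $\varepsilon_i\ge0$ with $\sum_i\varepsilon_i\le1/2$ such that, for all $x\in\Omega$ and $i\in[n]$,
\[
    \P\{0\le s_i(x)<g(x)\}\le\frac{\P\{s_i(x)<0\}\,\P\{s_i(x)\ge0\}}{4d\log n}+\varepsilon_i.
\]
\end{definition}

\begin{lemma}[First principle]\label{lem:slacks}
If the constraints are $g$-regular on $\Omega$, then $\max_S\E N_S\le4+4\max_S\E N_S^{\mathrm{sep}}$.
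\end{lemma}

\begin{proof}
Choose $S$ that maximizes $\E N_S$. Fix $B\subset S$ with $|B|=d$, and condition on $Z$ and $(v_j)_{j\in B}$. This decides every requirement for $B$ to be counted except the feasibility of $x_B$. Suppose that these requirements hold, and let $\pi_i$ be the conditional probability that $s_i(x_B)<0$. All sums and products below run over $S\setminus B$.

The conditional probability that $B$ is counted is $\prod_i(1-\pi_i)$. If $\sum_i\pi_i>d\log n$, this is at most $n^{-d}$. Otherwise, by regularity, the conditional probability that $B$ is counted but not separated is at most
\[
    \sum_i\Bigl(\frac{\pi_i(1-\pi_i)}{4d\log n}+\varepsilon_i\Bigr)\prod_{l\ne i}(1-\pi_l)
    \le\frac14\prod_l(1-\pi_l)+\sum_i\varepsilon_i\prod_{l\ne i}(1-\pi_l).
\]
The last product is the conditional probability that $B$ is counted in the program $S\setminus\{i\}$. Taking expectations and summing over the at most $n^d$ sets $B$ gives
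\[
    \E N_S-\E N_S^{\mathrm{sep}}
    \le1+\frac14\E N_S+\sum_{i\in S}\varepsilon_i\,\E N_{S\setminus\{i\}}
    \le1+\frac34\E N_S,
\]
where the last step uses the choice of $S$.
\end{proof}

\begin{lemma}[Second principle]\label{lem:multipliers}
For every $S$, we have $\E N_S^{\mathrm{sep}}\le14\,\E M_S$.
\end{lemma}

\begin{proof}
Condition on the constraints, and fix a basis $B$ with $\|a_j\|_2\le\Lambda$ for $j\in B$. Let $E$ be the set of $z$ such that $\lambda_B(z+th)\ge0$ for some real $t\in[0,T]$. Define $E'$ in the same way, with $m(z)\one$ in place of $0$. The remaining requirements on $B$ do not involve $Z$, so it suffices to show that $\P\{Z\in E\}\le14\,\P\{Z\in E'\}$.

For each integer $l\ge1$, set
\[
    E_l=\{z\in E:l\le\ell(z)<l+1\},\qquad y_l=\frac1{ld\Lambda}\sum_{j\in B}a_j.
\]
Then $\|y_l\|_2\le1$, and $|z^\top y_l|\le1$ on $E_l$. Comparing Gaussian densities gives $\P\{Z\in E_l\}\le e^{3/2}\P\{Z\in E_l+y_l\}$. Since $\ell$ is $1$-Lipschitz, we have $l-1\le\ell<l+2$ on $E_l+y_l$, so no point lies in more than three of these sets. Adding $y_l$ increases each multiplier by $1/(ld\Lambda)$, and $l\le2\ell$ on $E_l+y_l$. Hence $E_l+y_l\subset E'$. Sum over $l$ and use $3e^{3/2}<14$.
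\end{proof}

Together, the two lemmas show that $g$-regular constraints satisfy
\begin{equation}\label{eq:reduction}
    \max_S\E N_S\le4+56\max_S\E M_S.
\end{equation}
The third principle is deterministic.

\begin{proposition}[Third principle]\label{prop:progress}
Let $B_1,\ldots,B_M$ be distinct bases with feasible points $x_1,\ldots,x_M$, and suppose that their columns have norm at most $\Lambda$. Let $0\le t_1\le\cdots\le t_M$ and $0<m\le1/(d\Lambda)$. Assume that $\lambda_{B_k}(Z+t_kh)\ge m\one$ and $s_i(x_k)\ge g_k>0$ for all $k$ and all $i\notin B_k$. Set
\[
    g=\min_kg_k,\qquad X=1+\frac{(h-Z)^\top(x_M-x_1)}{mg}.
\]
\begin{enumerate}[label=(\alph*)]
\item \textbf{Bounded time:} $M\le1+\sqrt{X\log(1+t_M)}$.
\item \textbf{Bounded region:} If $\|x_k-x_l\|_2\le D$ for all $k,l$, then $M\le3d+\sqrt{dX\log(\rho X)}$, where $\rho=1+d\Lambda D/g$.
\item \textbf{No bounds on the scale:} Suppose that $\|v_i\|_2\le\Lambda$ for all $i$ and $g_k\ge\gamma\Lambda\jb{x_k}$ for all $k$, with $0<\gamma\le1$. Then
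\[
    M\le Cd^{5/2}Y^{1/2}\log^{3/2}Y,\qquad Y=\frac{1+\|Z\|_2}{m\Lambda\gamma}.
\]
\end{enumerate}
\end{proposition}

Its proof closes this section. We first draw the consequences.

\begin{corollary}[Shadow paths and Gaussian width]\label{cor:width}
Suppose that the constraints are $g$-regular on a bounded set $\Omega$, with $g$ constant. Then
\[
    \E N(T,\Omega,\Lambda)\le C\sqrt{\Theta\min\{\log(2+T),\,d\log\Theta\}},
    \qquad
    \Theta=d\Bigl(2+\frac{\Lambda w(\Omega)\sqrt{\log n}}g\Bigr).
\]
The same bound holds for every subprogram.
\end{corollary}

\begin{proof}
The diameter $D$ of $\Omega$ is at most $Cw(\Omega)$. By Gaussian concentration, $W=D+\sup_{x,x'\in\Omega}Z^\top(x-x')$ has $L^2$ norm at most $Cw(\Omega)$. For the robust bases of any subprogram, $X\le1+2d\Lambda\ell(Z)W/g$. The right side has expectation at most $C\Theta$, and $\rho\le C\Theta$. Now combine \eqref{eq:reduction} with parts (a) and (b), using the Cauchy--Schwarz and Jensen inequalities.
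\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1: Correctness.}
Suppose that round $i$ stops on the edge where $B\setminus\{j\}$ is tight, at time $t$. Then $Z-ta_i$ is a nonnegative combination of the columns in $B\setminus\{j\}$, and $a_i$ is not orthogonal to the edge. Thus $(B\setminus\{j\})\cup\{i\}$ is a basis of $P_i$ that is optimal for $Z$. If the path never reaches $\{s_i=0\}$, then $s_i<0$ on $P_{i-1}$ for all large $R$, so the program is infeasible.

If the final multipliers vanish on the constraints of $P_0$, they certify optimality for \eqref{eq:LP}. Conversely, if \eqref{eq:LP} has an optimal point, that point is interior to $P_0$ for large $R$, and complementary slackness forces these multipliers to vanish.

\step{Step 2: Bases of original constraints.}
By Fatou's lemma, it suffices to bound the expected number of pivots uniformly in a fixed $R$. The algorithm follows at most $n+1$ paths. The direction of each is independent of $Z$ and of the polytope in which it runs, so we may treat it as a fixed unit vector $h$.

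Scale each nonzero $v_i$ to have norm $1$, which does not change the optimal bases, and take $\Lambda=1$. The original constraints are $g$-regular on $\R^d$ with $g(x)=\gamma\jb x$ and $\varepsilon_i=1/(4n)$. A visited basis that uses no constraint of $P_0$ remains optimal when these constraints are deleted. Apply \eqref{eq:reduction} and Proposition~\ref{prop:progress}(c) with $Y=2d\ell(Z)(1+\|Z\|_2)/\gamma$. Since $\E Y\le Cd^{3/2}\sqrt{\log n}/\gamma$, the expected number of such bases on one path is at most $Cd^{13/4}\gamma^{-1/2}\log^2(n/\gamma)$.

\step{Step 3: The remaining bases.}
Their points lie in $\Omega=\{R\le\|x\|_2\le2R\sqrt d\}$, and $w(\Omega)\le2Rd$. The $n+2d$ constraints are $g$-regular on $\Omega$ with $g=\gamma R/(8d)$: take $\varepsilon_i=1/(4n)$ for the original ones and $\varepsilon_i=1/(8d)$ for those of $P_0$. Corollary~\ref{cor:width} bounds the expected number of these bases by $Cd^2\gamma^{-1/2}\log(n/\gamma)$. Summing over the paths proves the theorem.
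\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:progress}]
Assume $M\ge2$, and write $z_k=Z+t_kh$ and $\delta=mg$. For $k\ne l$,
\begin{equation}\label{eq:gap}
    z_k^\top(x_k-x_l)=\sum_{j\in B_k\setminus B_l}\lambda_{B_k}(z_k)_j\,s_j(x_l)\ge\delta.
\end{equation}

\step{Step 1: Bounded time.}
Let $u_k=h^\top(x_{k+1}-x_k)$ and $f_k=Z^\top(x_k-x_{k+1})$. By \eqref{eq:gap},
\begin{equation}\label{eq:twosided}
    f_k-t_ku_k\ge\delta,\qquad t_{k+1}u_k-f_k\ge\delta.
\end{equation}
Adding gives $(t_{k+1}-t_k)u_k\ge2\delta$. In particular, $t_{k+1}>t_k$, $u_k>0$, and $f_k>0$. Set $\phi_k=(h-Z)^\top x_k$ and $\tau_k=1+t_k$. Then
\[
    \phi_{k+1}-\phi_k=u_k+f_k\ge\delta+\tau_ku_k
    \ge\delta\,\frac{\tau_{k+1}+\tau_k}{\tau_{k+1}-\tau_k}
    \ge\frac{\delta}{\log(\tau_{k+1}/\tau_k)}.
\]
The Cauchy--Schwarz inequality now yields
\begin{equation}\label{eq:run}
    (l-k)^2\le\frac{\phi_l-\phi_k}\delta\,\log\frac{\tau_l}{\tau_k}\qquad(k\le l),
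\end{equation}
which proves (a).

\step{Step 2: Bounded region.}
Let $\omega_k=z_M^\top(x_M-x_k)$. For $k<M$, \eqref{eq:twosided} and $f_k>0$ give
\[
    \omega_k-\omega_{k+1}=t_Mu_k-f_k\ge\frac{t_M}{t_{k+1}}(t_{k+1}u_k-f_k)\ge\frac{\delta t_M}{\tau_{k+1}}.
\]
Thus $\omega_k$ decreases to $\omega_M=0$, and $\tau_{k+1}\ge\delta t_M/\omega_k$. On the other hand, optimality of $x_l$ for $z_l$ gives
\[
    \delta X\ge\phi_M-\phi_l\ge\tau_l\,h^\top(x_M-x_l)\ge\tau_l\omega_l/t_M.
\]
Therefore
\begin{equation}\label{eq:ratio}
    \tau_l/\tau_{k+1}\le X\omega_k/\omega_l\qquad(k<l<M).
\end{equation}
For $k<M$, let $\mu_k$ be the largest coordinate of $\lambda_{B_M}(z_M)$ on $B_M\setminus B_k$. It takes at most $d$ values. For $j\in B_M$, we have $s_j(x_k)=a_j^\top(x_M-x_k)\le\Lambda D$, so \eqref{eq:gap} gives $g\mu_k\le\omega_k\le\rho g\mu_k$.

Split $\{1,\ldots,M-1\}$ into runs: a run starts at the first unused index $k$ and ends at the last $l$ with $\mu_l=\mu_k$. There are at most $d$ runs, and each has $\omega_k/\omega_l\le\rho$. By \eqref{eq:ratio} and by \eqref{eq:run} for the pair $k+1,l$, the length of a run is at most $2+\sqrt{\delta^{-1}(\phi_l-\phi_k)\log(\rho X)}$. Summing and applying the Cauchy--Schwarz inequality proves (b).

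\step{Step 3: Counting scales.}
Let $\omega_k'=z_1^\top(x_1-x_k)$, which increases with $k$ by \eqref{eq:twosided}. For $1<k<M$, let $\mu_k'$ be the largest coordinate of $\lambda_{B_1}(z_1)$ on $B_1\setminus B_k$. Since $s_j(x)\le\Lambda\jb x$, \eqref{eq:gap} gives
\[
    \gamma\Lambda\jb{x_k}\mu_k\le\omega_k\le d\Lambda\jb{x_k}\mu_k,
    \qquad
    \gamma\Lambda\jb{x_k}\mu_k'\le\omega_k'\le d\Lambda\jb{x_k}\mu_k'.
\]
Suppose that $k<l$ and $(\mu_k,\mu_k')=(\mu_l,\mu_l')$. Then $\omega_l\le\omega_k$ and $\omega_k'\le\omega_l'$ imply $\gamma/d\le\jb{x_l}/\jb{x_k}\le d/\gamma$. There are at most $d^2$ such pairs of values, and $d/\gamma\le Y$. Hence the points $x_k$ occupy at most $Cd^2\log Y$ of the shells $2^j\le\jb x<2^{j+1}$.

For the points in one shell, we have $X\le1+4Y$ and $\rho\le1+4Y$. By (b), a shell contains at most $C\sqrt{dY\log Y}$ points. This proves (c).
\end{proof}

\section{Applications}\label{sec:applications}

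The proof of Theorem~\ref{thm:main} used only the terms $\varepsilon_i$ in Definition~\ref{def:regular}. The other term makes the dependence on $n$ logarithmic. To use it, we compare small-ball probabilities with tail probabilities.

\begin{lemma}[Small balls and tails]\label{lem:tails}
Let $X=X_0+X_1+\cdots+X_K$ have independent summands, with $\cL(X_l,g)\le\kappa\le1/4$ for $1\le l\le K$. Then
\[
    \P\{|X|\le g\}\le4K\kappa\min\bigl\{\P\{X>g\},\P\{X<-g\}\bigr\}+2^{-K}.
\]
\end{lemma}

\begin{proof}
For $l\ge1$, let $m_l$ be a median of $X_l$, and set $p_l=\P\{X-X_l\ge-g-m_l\}$. By independence,
\[
    \P\{|X|\le g,\ X_l\le m_l\}\le\kappa p_l,
    \qquad
    \P\{X>g\}\ge p_l\,\P\{X_l>m_l+2g\}\ge p_l/4.
\]
The probability that $X_l>m_l$ for all $l\ge1$ is at most $2^{-K}$. A union bound gives the estimate with the upper tail. For the lower tail, replace $X$ by $-X$.
\end{proof}

\subsection{Arbitrary i.i.d.\ noise: the structure of vertices}\label{sec:iid}

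In this subsection, $b$ and $\bar a_1,\ldots,\bar a_n$ are deterministic, and $a_i=\bar a_i+\sigma(\xi_{i1},\ldots,\xi_{id})$, where the $\xi_{ij}$ are independent copies of any nonconstant random variable $\xi$. Fix $0<r\le R$ and $\Lambda\ge\sigma\sqrt d$, and set
\begin{equation}\label{eq:omega}
    L=\log\frac{n\Lambda R}{\sigma r},\qquad k=\lceil L^{16}\rceil,\qquad
    \Omega_0=\{x:\|x\|_2\le R,\ \dist(x,\Sigma_k)\ge r\}.
\end{equation}

\begin{theorem}[Shadow paths away from sparse vectors]\label{thm:iid}
There is an event $\mathcal E$ with $\P(\mathcal E^c)\le2e^{-d}+\P\{\max_i\|a_i\|_2>\Lambda\}$ such that, for every fixed $h$,
\[
    \E\bigl[N(\infty,\Omega_0,\Lambda)\one_{\mathcal E}\bigr]\le Cd^{5/4}(\Lambda/\sigma)^{3/2}(R/r)^{1/2}L^6.
\]
\end{theorem}

By scaling the constraints, we may assume that $\sigma=1$. We may also assume that $k<d$, since otherwise $\Omega_0$ is empty, and that $L$ exceeds a large constant, since otherwise $n$ is bounded.

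An \emph{$\eta$-cell} is an interval $[l\eta,(l+1)\eta)$ with $l\in\mathbb Z$. Call $x$ \emph{$(\eta,Q)$-spread} if there is a set $J\subset[d]$ with $|J|\ge d/L$ such that each $\eta$-cell contains at most $|J|/Q$ of the coordinates indexed by $J$. For a small constant $c$, set
\[
    \eta_\nu=\frac{cr}{\sqrt k\,(\Lambda\sqrt L)^\nu}\quad(\nu\ge0),
    \qquad Q_1=L^6,\qquad Q_2=L^{7/2}\sqrt d.
\]
For $\nu=1,2$, let $\Omega_\nu$ be the set of $(\eta_\nu,Q_\nu)$-spread points of $\Omega_{\nu-1}$.

\begin{proposition}[Vertices are spread]\label{prop:spread}
Under these assumptions, the following hold.
\begin{enumerate}[label=(\alph*)]
\item For all $x\in\Omega_2$ and $i\in[n]$,
\[
    \P\{|s_i(x)|\le\eta_2\}\le\frac C{dL^{3/2}}\,\P\{s_i(x)<0\}\,\P\{s_i(x)\ge0\}+n^{-3}.
\]
\item Outside an event of probability $2e^{-d}$, if $\max_i\|a_i\|_2\le\Lambda$, then every feasible $x\in\Omega_0$ with at least $d-2d/L$ tight constraints belongs to $\Omega_2$.
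\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: Anti-concentration at three scales.}
We claim that, if $\nu\in\{0,1,2\}$, $x\in\Omega_\nu$, and $\|y-x\|_\infty\le\eta_{\nu+1}$, then
\begin{equation}\label{eq:hazard}
    \P\{|s_i(y)|\le\eta_\nu\}
    \le\kappa_\nu\min\bigl\{\P\{s_i(y)>\eta_\nu\},\P\{s_i(y)<-\eta_\nu\}\bigr\}+n^{-3},
\end{equation}
where $\kappa_0=CL^{-13/2}$ and $\kappa_\nu=CL^2/(Q_\nu\sqrt d)$ for $\nu=1,2$. Take $K=\lceil5L\rceil$, so that $2^{-K}\le n^{-3}$. By Lemma~\ref{lem:tails}, it suffices to find $K$ disjoint blocks $I\subset[d]$ with $\cL(\sum_{j\in I}y_j\xi_{ij},\eta_\nu)\le\kappa_\nu/(4K)$.

For $\nu=0$, we have $\|y-x\|_2\le\eta_1\sqrt d\le r/2$, so $\dist(y,\Sigma_k)\ge r/2$. Sort the coordinates of $y$ by decreasing modulus and deal them cyclically into $k$ piles. Each coordinate dominates all those dealt in the next round, so each pile has Euclidean norm at least $r/(2\sqrt k)$. By Lemma~\ref{lem:weak}, the sum over one pile has concentration at most $1-c$ at scale $\eta_0$. Form $K$ blocks of $\lfloor k/K\rfloor$ piles. Lemma~\ref{lem:standard}(ii) bounds the concentration of each block by $C\sqrt{K/k}\le CL^{-15/2}$, as required.

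For $\nu=1,2$, let $J$ witness that $x$ is spread. Sort $J$ by the values $x_j$ and deal it cyclically into $K$ blocks. Since $d>L^{16}$, we have $Q_\nu K\le d/L\le|J|$. Each block $I$ therefore has $|I|\ge|J|/(2K)$, and at most $|J|/(Q_\nu K)+1\le4|I|/Q_\nu$ of its coordinates $x_j$ lie in one $\eta_\nu$-cell. Hence an interval of length $\eta_\nu$ contains at most $16|I|/Q_\nu$ of the $y_j$, $j\in I$. Lemma~\ref{lem:halasz} bounds the concentration of the block by $C/(Q_\nu\sqrt{|I|})\le CL/(Q_\nu\sqrt d)$.

This proves \eqref{eq:hazard}. Taking $\nu=2$ and $y=x$ and using $\min\{p,1-p\}\le2p(1-p)$ gives (a).

\step{Step 2: Rounding.}
Fix $\nu\in\{0,1\}$, and write $\eta=\eta_{\nu+1}$, $Q=Q_{\nu+1}$, and $\kappa=\kappa_\nu$. Then $1/d\le\kappa\le1$ and $Q\kappa=CL^{-1/2}$. Let $\mathcal G$ be the set of vectors obtained from points of $\Omega_\nu\setminus\Omega_{\nu+1}$ by moving each coordinate to an endpoint of its $\eta$-cell.

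Suppose that $\max_i\|a_i\|_2\le\Lambda$ and that some feasible $x\in\Omega_\nu\setminus\Omega_{\nu+1}$ has at least $d-2d/L$ tight constraints. Round its coordinates independently and without bias to obtain $y\in\mathcal G$. By Hoeffding's inequality, $|a_i^\top(y-x)|>\eta\Lambda\sqrt L=\eta_\nu$ with probability at most $2e^{-2L}<1/n$. Thus some $y\in\mathcal G$ satisfies
\begin{equation}\label{eq:netevent}
    s_i(y)\ge-\eta_\nu\text{ for all }i,
    \qquad |s_i(y)|\le\eta_\nu\text{ for at least }d-2d/L\text{ indices }i.
\end{equation}

\step{Step 3: The size of the net.}
Let $x\in\Omega_\nu\setminus\Omega_{\nu+1}$ and $p=\lceil d/(LQ)\rceil$. Form $J$ by taking $p$ coordinates from each $\eta$-cell that contains at least $p$, and all coordinates from the other cells. If $|J|\ge Qp$, then $x$ would be $(\eta,Q)$-spread. Hence $|J|<Qp\le2d/L$. It follows that fewer than $Q$ cells contain all but $2d/L$ coordinates of $x$.

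At most $e^{CL}$ cells meet $[-R,R]$. A point of $\mathcal G$ is specified by these fewer than $Q$ cells, the set of exceptional coordinates, the cell of each coordinate, and the endpoints chosen. Since $Q\le d/L$,
\[
    |\mathcal G|\le e^{CL(Q+2d/L)}\,2^d\,Q^d\,2^d\le(CQ)^d.
\]

\step{Step 4: The union bound.}
Fix $y\in\mathcal G$, and let
\[
    W=\prod_{i=1}^n\Bigl(\one_{\{s_i(y)>\eta_\nu\}}+\kappa^{-1}\one_{\{|s_i(y)|\le\eta_\nu\}}\Bigr).
\]
By \eqref{eq:hazard}, the $i$th factor has expectation at most
\[
    \P\{s_i(y)>\eta_\nu\}+\P\{s_i(y)<-\eta_\nu\}+dn^{-3}\le1+1/n.
\]
Thus $\E W\le e$. On the event \eqref{eq:netevent}, we have $W\ge\kappa^{-(d-2d/L)}$. Since $\kappa\ge1/d$ and $L\ge\log d$, Markov's inequality bounds the probability of this event by $(C\kappa)^d$. Summing over $\mathcal G$ gives $(CQ\kappa)^d\le e^{-d}$, because $L$ is large. The cases $\nu=0$ and $\nu=1$ together prove (b).
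\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iid}]
Let $\mathcal E$ be the event that $\max_i\|a_i\|_2\le\Lambda$ and the conclusion of Proposition~\ref{prop:spread}(b) holds. On $\mathcal E$, we have $N(\infty,\Omega_0,\Lambda)=N(\infty,\Omega_2,\Lambda)$. Since $L\ge\log n$ and $L$ is large, part (a) shows that the constraints are $\eta_2$-regular on $\Omega_2$. Apply Corollary~\ref{cor:width} with $w(\Omega_2)\le R\sqrt d$. Here $\Theta\le Cd^{3/2}\Lambda^3(R/r)L^{19/2}$ and $\log\Theta\le CL$.
\end{proof}

\subsection{Linear programming with random constraints}\label{sec:average}

Now let $b=\one$ and $K_A=\{x:A^\top x\le\one\}$. We find the first vertex by growing a random box around the origin. This takes a single shadow path, which stays away from sparse vectors.

\begin{algorithm}[ht]
\caption{Shadow vertex method for $b=\one$}\label{alg:random}
\begin{algorithmic}[1]
\STATE Draw $Z$ and $\beta_j^\pm$ as in Algorithm~\ref{alg:general}. Set $p_j=\pm\beta_j^\pm/\sqrt d$, where $\pm$ is the sign of $Z_j$.
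\STATE Let $P=\{(x,\tau)\in\R^{d+1}:x\in K_A,\ \pm\sqrt d\,x_j\le\beta_j^\pm\tau\text{ for all }j\}$.
\STATE Move from the origin along the edge $\{\tau(p,1):\tau\ge0\}$ until a constraint of $K_A$ becomes tight.
\STATE \textbf{Phase I:} Follow the shadow path in $P$ from $(Z,-Z^\top p)$ toward $e_{d+1}$ until the basis is optimal for $(Z,0)$.
\STATE \textbf{Phase II:} Keep the basic constraints of $K_A$, and follow the shadow path in $K_A$ from $Z$ toward $h$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Set $H=\log^{C_1}n$ for a large constant $C_1$, and choose $C$ large after $C_1$. Use the notation of Section~\ref{sec:iid} with $\sigma=1$, $R=H$, $r=1/(8H)$, and $\Lambda=H\sqrt d$. Then $\log n\le L\le2\log n$ and $d\ge\log^Cn>k$. Write $\widehat Z=Z/\|Z\|_2$.

\step{Step 1: The event $\mathcal E$.}
Let $\mathcal E$ be the event that the conclusion of Proposition~\ref{prop:spread}(b) and the following statements hold.
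\begin{enumerate}[label=(E\arabic*),leftmargin=3em]
\item $\|x\|_2\le H$ for all $x\in K_A$.
\item $\|a_i\|_2\le\Lambda$ and $|a_i^\top u|\le H$ for all $i$ and all $u\in\{p,\widehat Z,h\}$.
\item $\|Z\|_2\le2\sqrt d$, $\|Z\|_1\ge d/2$, $|h^\top\widehat Z|\le1/2$, and $\max\{\|\widehat Z\|_\infty,\|h\|_\infty\}\le1/(16H^2\sqrt k)$.
\item Every interval of length $L^{-9}d^{-1/2}$ contains at most $L^{-5}\sqrt d$ of the numbers $\beta_j^\pm$.
\end{enumerate}
Each fails with probability at most $1/n$. For (E1), Lemmas~\ref{lem:weak} and~\ref{lem:standard}(iii) show that every half-space $\{a:a^\top u\ge c\}$ with $u\in\Sph^{d-1}$ contains a column of $A$. Statement (E2) follows from Lemma~\ref{lem:standard}(iv), since $p,\widehat Z,h$ are independent of $A$. Statement (E3) follows from Gaussian concentration. For (E4), cover $[1,2]$ by overlapping intervals of twice the stated length. Each contains at most $4L^{-9}\sqrt d$ of the numbers on average, so Chernoff's inequality applies.

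\step{Step 2: Correctness.}
The vector $(Z,-Z^\top p)$ is the combination of the $d$ box constraints tight on the initial edge with coefficients $|Z_j|/\sqrt d$. Thus Phase~I starts at an optimal basis. On $P$ we have $\tau\ge0$, so by (E1) every objective $(Z,-t)$ with $t\ge0$ is bounded above, and Phase~I terminates as described.

For the objective $(Z,0)$, the last coordinate forces all box multipliers to vanish. Almost surely, $Z$ is not in the span of $d-1$ columns of $A$. The final basis therefore contains exactly $d$ constraints of $K_A$, and they form a basis optimal for $Z$. Phase~II then solves \eqref{eq:LP}.

\step{Step 3: The path avoids sparse vectors.}
Work on $\mathcal E$. A vertex $(x,\tau)$ in Phase~I has $\tau\ge1/H$, because this holds initially by (E2) and $\tau$ never decreases. The point $x$ maximizes $Z^\top x$ on the slice of $P$ at height $\tau$, which contains $p/H$. Hence $\widehat Z^\top x\ge\widehat Z^\top p/H\ge1/(4H)$.

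A vertex $x$ in Phase~II is optimal for a unit vector $u=\theta\widehat Z+\theta'h$ with $\theta,\theta'\ge0$. By (E3), $\theta+\theta'\le2$. By (E2), $u/(2H)\in K_A$, so $u^\top x\ge1/(2H)$.

In both phases, $u^\top x\ge1/(4H)$ for a unit vector $u$ with $\|u\|_\infty\le1/(8H^2\sqrt k)$. By (E1), any $k$ coordinates contribute at most $1/(8H)$ to $u^\top x$. Thus $\dist(x,\Sigma_k)\ge r$, and $x\in\Omega_0$.

\step{Step 4: The vertices are spread.}
If at least $d-2d/L$ constraints of $K_A$ are tight at $x$, then $x\in\Omega_2$ by Proposition~\ref{prop:spread}(b). Otherwise we are in Phase~I, and $x_j=\pm\beta_j^\pm\tau/\sqrt d$ on a set $J$ with $|J|\ge2d/L$. The coordinates of $J$ in one $\eta_2$-cell come from numbers $\beta_j^\pm$ in an interval of length $\eta_2\sqrt d/\tau\le L^{-9}d^{-1/2}$. By (E4), there are at most $L^{-5}\sqrt d\le|J|/Q_2$ of them. Again $x\in\Omega_2$.

\step{Step 5: Counting pivots.}
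Every basis of $P$ contains a box constraint, so $\tau\le H\sqrt d$ at its vertex. On $\mathcal E$, Phase~I therefore stays in $\Omega'=\Omega_2\times[1/H,H\sqrt d]$, and $w(\Omega')\le2H\sqrt d$. At a fixed point of $\Omega'$, the slack of a box constraint lies in $[0,\eta_2)$ with probability at most $\eta_2H\le1/(8d)$. Together with Proposition~\ref{prop:spread}(a), this shows that the constraints of $P$ are $\eta_2$-regular on $\Omega'$, and those of $K_A$ are $\eta_2$-regular on $\Omega_2$. The box constraints have norm at most $\Lambda$. Since $1/\eta_2\le d\log^{O(1)}n$, Corollary~\ref{cor:width} applies to both programs with $\Theta\le d^3\log^{O(1)}n$.

Let $Z_0\sim N(0,1)$ be independent of everything else. If $|Z_0|\le1$, which has probability more than $1/2$, then on $\mathcal E$ every objective of Phase~I has the form $(Z,Z_0)\pm te_{d+1}$ with $0\le t\le5\sqrt d$. Two applications of the corollary with $T=5\sqrt d$ bound the contribution of Phase~I by $d^{3/2}\log^{O(1)}n$.

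For fixed $h$, the corollary with $T=\infty$ bounds the contribution of Phase~II by $d^2\log^{O(1)}n$. For uniform $h$, write $h=Z'/\|Z'\|_2$ with $Z'$ an independent copy of $Z$. Every objective of Phase~II is a positive multiple of $Z+sZ'$ or of $Z'+sZ$ with $s\in[0,1]$. Apply the corollary conditionally on $Z'$ with $T=\|Z'\|_2$, and then with the roles of $Z$ and $Z'$ exchanged. This gives $d^{3/2}\log^{O(1)}n$.
\end{proof}

\begin{remark}[Finite moments]
The tail assumption was used only for (E2). If $h$ is uniform, the randomness of $p,\widehat Z,h$ gives (E2) with probability $1-1/n$ whenever $\max_i\|a_i\|_2\le\sqrt d\log n$. Thus part (i) holds for every centered unit-variance $\xi$, with $\P\{\max_i\|a_i\|_2>\sqrt d\log n\}$ added to the failure probability. By truncation at $\sqrt d$ and Chernoff's inequality, this term tends to zero if $\xi$ has a finite moment of order $s>4$ and $n=o(d^{s/2-1})$.
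\end{remark}

\subsection{Gaussian noise}

For Gaussian noise, only logarithmically many scales matter, so part (a) of Proposition~\ref{prop:progress} can replace part (c).

\begin{theorem}[Smoothed shadow bound]\label{thm:gauss}
Let $0<\sigma\le d^{-1/2}$ and $\|(\bar a_i,\bar b_i)\|_2\le1$. Let $a_i\sim N(\bar a_i,\sigma^2I_d)$, and let either $b=\one$ or $b_i\sim N(\bar b_i,\sigma^2)$, all independently. For every fixed $h$, the expected number of bases that are optimal for some $Z+th$, $t\ge0$, is at most
\[
    Cd^{5/4}\sigma^{-1/2}\log^4(n/\sigma).
\]
\end{theorem}

These are the two types of shadow path used by the algorithm of \cite{BH}.

\begin{proof}
\textbf{Step 1: A polynomial bound.}
Take $\Lambda=C\sqrt{\log n}$, so that the event $\mathcal F=\{\max_i\|v_i\|_2\le\Lambda\}$ fails with probability at most $n^{-d}$. Its complement contributes at most $1$ to any expected number of bases. Let $\Omega=\{\|x\|_2\ge1/\Lambda\}$ if $b=\one$, and $\Omega=\R^d$ otherwise. On $\mathcal F$, every $x_B$ lies in $\Omega$.

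For $x\in\Omega$, the slack $s_i(x)$ is Gaussian with standard deviation at least $\sigma\jb x/(2\Lambda)$. Write it as a sum of $\lceil\log_2(2n)\rceil$ i.i.d.\ terms. Lemma~\ref{lem:tails} shows that the constraints are $g$-regular on $\Omega$ with
\[
    g(x)=\gamma\Lambda\jb x,\qquad\gamma=\frac{c\sigma}{d\log^{7/2}n}.
\]
By Proposition~\ref{prop:progress}(c) and \eqref{eq:reduction}, there is $\Pi=(n/\sigma)^C$ with two properties, valid for every subprogram and every $h$. First, $\E[M^2\one_{\mathcal F}]\le\Pi^2$. Second, the expectation in the theorem is at most $\Pi$. By \eqref{eq:reduction}, it remains to bound $\E M$ for a fixed subprogram.

\step{Step 2: Excluding extreme scales.}
Let $\mathcal B$ be the set of bases with $x_B$ feasible and with strictly positive multipliers for some objective in $\operatorname{span}\{h,Z\}$. Step~1, applied to the four pairs $(\pm Z,\pm h)$, gives $\E|\mathcal B|\le4\Pi$. We consider five random sets $\mathcal Y\subset\R$, each paired with a transformation $A\mapsto A^u$, $u\ge0$.

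For each $y\in\{\pm h,\pm Z\}$, let $\mathcal Y=\{1/(y^\top x_B):B\in\mathcal B,\ y^\top x_B>0\}$ and $a_i^u=a_i+ub_iy$. If $y^\top x_B>0$, then $A_B^u=(I+uyx_B^\top)A_B$ is invertible, and both $x_B$ and its slacks are divided by $1+uy^\top x_B$. The same positive multipliers still give an objective in $\operatorname{span}\{h,Z\}$, so $B$ stays in $\mathcal B$.

For the fifth set, let $\mathcal Y$ consist of the finite endpoints of the intervals $\{s\in\R:\lambda_B(h+sZ)\ge0\}$, $B\in\mathcal B$. Let $A^u=(I+uZy^\top)A$, where $y\in\operatorname{span}\{h,Z\}$ satisfies $y^\top h=1$ and $y^\top Z=0$. This map preserves $\mathcal B$ and shifts the intervals by $u$. Since $d\ge3$, we have $\E[\|y\|_2\|Z\|_2]\le C\sqrt d$.

In all five cases, $\mathcal Y(A^u)\supset\mathcal Y(A)+u$ and $\E|\mathcal Y|\le8\Pi$. Apply Lemma~\ref{lem:standard}(v) to each column, conditionally on $(b,Z)$. After enlarging $\Pi$, the laws of $(A^u,b,Z)$ and $(A,b,Z)$ are within total variation distance $\Pi u$. Therefore
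\[
    \P\{\mathcal Y\cap(0,\eta)\ne\emptyset\}\le\Pi u+\P\{\mathcal Y\cap(u,u+\eta)\ne\emptyset\}.
\]
Averaging over $u\in[0,\sqrt\eta]$ bounds the left side by $9\Pi\sqrt\eta$. Take $\eta=\Pi^{-6}$. By the Cauchy--Schwarz inequality, the event that one of the five sets meets $(0,\eta)$ contributes at most $C$ to $\E[M\one_{\mathcal F}]$.

\step{Step 3: The remaining scales.}
Suppose that none of the five sets meets $(0,\eta)$, and order the robust bases as in Proposition~\ref{prop:progress}. They belong to $\mathcal B$, so $|h^\top x_k|\le1/\eta$ and $|Z^\top x_k|\le1/\eta$. If $k<M$ and $t_k>0$, the interval of $B_k$ contains $1/t_k$ and, by \eqref{eq:gap}, omits $1/t_M$. It thus has an endpoint in $(0,1/t_k]$, which forces $t_k\le1/\eta$.

Split the points $x_k$, $k<M$, among the region $\jb x\ge1/\eta$ and the $O(\log\Pi)$ dyadic shells below it. In each part, $X\le1+4Y$ with $Y=2d\ell(Z)(1+\|Z\|_2)/\gamma$. Proposition~\ref{prop:progress}(a) gives $M\le CY^{1/2}\log^{3/2}\Pi$. Finally, $\E Y^{1/2}\le Cd^{5/4}\sigma^{-1/2}\log^2n$.
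\end{proof}

\subsection{Discrete noise: a lower bound}

\begin{theorem}[Few random bits]\label{thm:lower}
Let $n\ge C$, $2\le q\le n^{1/12}$, $\log n\le d\le n^{1/4}$, and $0<\sigma\le1/(4d)$. In the model of Remark~\ref{rem:examples}, let $\xi$ be uniform on $q$ equally spaced points from $-1$ to $1$. There are vectors $\bar v_i$ of norm at most $1$ such that, with probability at least $c$, the feasible region is a polytope and the shadow path from $Z$ toward $e_1$ visits at least $n^{\log n/(120\log q)}$ distinct vertices.
\end{theorem}

The hard polytope is a deformed product in the spirit of Amenta and Ziegler \cite{AZ}, flattened as in \cite{Bla}. We then arrange that the noise leaves it unchanged.

\begin{proof}
Set $k=\lfloor n^{1/4}\rfloor$ and $l=\lfloor\log n/(12\log q)\rfloor\ge1$. Then $2l\le d$.

\step{Step 1: A polytope with a long path.}
On $[0,1]$, let $\varphi$ be the linear interpolation of $x(1-x)$ at the multiples of $1/k$, and let $\Delta(x)=\dist(kx,2\mathbb Z)$. With $\varepsilon=k^{-2}$, both functions $\varphi\pm\varepsilon\Delta$ are concave. Define
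\[
    F_1=\varphi,\qquad F_{j+1}=\varphi+\tfrac\varepsilon2F_j\circ\Delta,\qquad G_j=\{(x,y):0\le x\le1,\ y\le F_j(x)\}.
\]
By induction, $F_j$ is $2$-Lipschitz and has at least $(k-1)^j$ breakpoints in $(0,1)$. The set $G_{j+1}$ is the projection to $(x,y)$ of
\[
    0\le x\le1,\qquad(x',y')\in G_j,\qquad y-\tfrac\varepsilon2y'\pm\varepsilon x'\le\varphi(x)\pm\varepsilon\Delta(x),
\]
because $\frac\varepsilon2F_j(x')-\varepsilon|x'-\Delta(x)|$ is largest at $x'=\Delta(x)$. Hence $G_l$ is the projection to the first two coordinates of a polyhedron in $\R^{2l}$ with at most $l(2k+2)$ inequalities. Intersect this polyhedron with a box large enough to retain a preimage of the graph of $F_l$. Translate it into the nonnegative orthant, and multiply all but the first two coordinates by $\eta>0$. Call the resulting polytope $P$.

Suppose that $Z_2>0$ and $Z_1<-2Z_2$, which has constant probability. Each breakpoint of $F_l$ is then the unique maximizer of $(Z_1+t)x+Z_2y$ on $G_l$ for some $t>0$. For these finitely many $t$, the optimal faces of $P$ are pairwise disjoint once $\eta$ is small enough. We may therefore fix $\eta$ so that, with constant probability, the path in $P$ has at least $(k-1)^l\ge n^{l/5}\ge n^{\log n/(120\log q)}$ vertices.

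\step{Step 2: Surviving the noise.}
Write points of $\R^d$ as $(x',x'')$ with $x'\in\R^{2l}$. Take the inequalities of $P$, scaled to norm $1/2$, together with $\pm\frac12x''_j\le0$ for all $j$. There are at most $\sqrt n$ of them. In each, subtract $\sigma$ from the coefficients of $x'$ and add $\sigma$ to the right side. Repeat each at least $\lfloor\sqrt n\rfloor$ times to obtain $\bar v_1,\ldots,\bar v_n$.

Since $P$ lies in the nonnegative orthant, every perturbed copy is valid on $P\times\{0\}$. Call a copy exact if the noise cancels all $2l+1$ shifts. This has probability $q^{-2l-1}\ge n^{-1/4}$, so with probability at least $1/2$ every inequality has an exact copy. In that case, a feasible point satisfies $\frac12\|x''\|_\infty\le\sigma\|x''\|_1\le\frac14\|x''\|_\infty$. Thus $x''=0$, and then $x'\in P$. The feasible region is $P\times\{0\}$, and Step~1 applies.
\end{proof}

\section{Discussion and further questions}\label{sec:discussion}

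\paragraph{Necessity of excluding sparse vectors.}
The polytope in Theorem~\ref{thm:lower} consists of $O(\log n)$-sparse vectors. Thus some exceptional set is needed in Theorem~\ref{thm:iid}, although we have not optimized the exponent $16$ in \eqref{eq:omega}. For sign noise, is the expected length of the whole path at most $(n/\sigma)^{O(\log n)}$? The lower bound concerns only the shadow vertex rule. Is another pivot rule polynomial with one random bit per entry?

\paragraph{Sharp asymptotics.}
Theorem~\ref{thm:average} is an upper bound, and for a fixed objective it loses a factor $\sqrt d$. For Gaussian entries, the proof of Theorem~\ref{thm:gauss} removes this loss by approximate invariance under linear maps, which discrete laws lack. Does the bound $d^{3/2}\log^Cn$ hold for every delocalized objective? Is the leading constant in the number of pivots universal, as it is for the optimal value?

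\paragraph{Few constraints.}
We assumed $n\ge Cd$ to bound the radius of $K_A$. It would be interesting to count pivots for random signs down to $n/d=2$, where the Gaussian feasible region ceases to be bounded.

\appendix

\section{Technical tools}\label{sec:tools}

Here $\xi_1,\xi_2,\ldots$ are independent copies of a nonconstant random variable $\xi$. Let $\bar\xi_j=\xi_j-\xi_j'$, where the $\xi_j'$ are further independent copies. Fix $c_0>0$ with $p_0=\P\{|\bar\xi_1|\ge c_0\}>0$.

\begin{lemma}[Standard inequalities]\label{lem:standard}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \textbf{Esseen's inequality} \cite{Ess}. For every real random variable $X$, we have $\cL(X,1)\le C\int_{-1}^1|\E e^{i\theta X}|\,d\theta$.
\item \textbf{Kolmogorov--Rogozin inequality} \cite{Ess}. If $X_1,\ldots,X_m$ are independent and $\cL(X_j,t)\le1-\delta$ for all $j$, then $\cL(\sum_jX_j,t)\le C/\sqrt{\delta m}$.
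\item \textbf{Nets for half-spaces} \cite{BEHW}. Let $a_1,\ldots,a_n$ be i.i.d.\ in $\R^d$, let $\delta>0$, and suppose that $n\ge C(\delta)d$. With probability at least $1-e^{-c(\delta)n}$, every half-space of probability at least $\delta$ contains some $a_i$.
\item \textbf{Sub-Weibull sums} \cite[Theorem~3.1]{KC}. If $\xi$ is centered and $\|\xi\|_{\psi_\alpha}<\infty$, then $\P\{|\sum_jy_j\xi_j|>t\|y\|_2\}\le2\exp(-ct^{\min\{\alpha,1\}})$ for $t\ge1$.
\item \textbf{Nearby Gaussian laws.} If $a\sim N(\mu,\sigma^2I_d)$, then the laws of $a$ and $(I+U)a+y$ are within total variation distance $C(\|U\|_{\mathrm{HS}}+\|U\mu+y\|_2/\sigma)$. This follows from Pinsker's inequality.
\end{enumerate}
\end{lemma}

\begin{lemma}[Weak anti-concentration]\label{lem:weak}
For every unit vector $y$, the sum $S=\sum_jy_j\xi_j$ satisfies $\cL(S,c)\le1-c$. If $\xi$ is centered with unit variance, then also $\P\{S\ge c\}\ge c$.
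\end{lemma}

\begin{proof}
The variable $\sum_jy_j^2\one_{\{|\bar\xi_j|\ge c_0\}}$ lies in $[0,1]$ and has mean $p_0$, so it is at least $p_0/2$ with probability at least $p_0/2$. Given the moduli $|\bar\xi_j|$, the sum $\bar S=\sum_jy_j\bar\xi_j$ is a Rademacher sum. The Paley--Zygmund inequality gives $\P\{|\bar S|>2c\}\ge2c$ for small $c$. The first claim follows from $\cL(S,c)^2\le\P\{|\bar S|\le2c\}$. For the second, $\E S_+=\frac12\E|S|\ge c^2/2$ and $\E S_+^2\le1$, so the Paley--Zygmund inequality applies to $S_+$.
\end{proof}

The last estimate is of the type proved by Hal\'asz \cite{Hal}. We include a proof of the form that we use.

\begin{lemma}[Spread coefficients]\label{lem:halasz}
Suppose that $Q\ge C$ and that every interval of length $\eta$ contains at most $m/Q$ of the numbers $y_1,\ldots,y_m$. Then
\[
    \cL\Bigl(\sum_{j=1}^my_j\xi_j,\eta\Bigr)\le\frac C{Q\sqrt m}.
\]
\end{lemma}

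\begin{proof}
Scale so that $\eta=1$, and set $\Psi(\theta)=(\sum_j(1-\cos\theta y_j))^{1/2}$. This function is continuous, even, and subadditive, since $2\Psi(\theta)^2=\sum_j|1-e^{i\theta y_j}|^2$. The bound $u\le\exp(-(1-u^2)/2)$ and Jensen's inequality give
\[
    \prod_j\bigl|\E e^{i\theta y_j\xi}\bigr|
    \le\exp\bigl(-\tfrac12\E\Psi(\theta\bar\xi_1)^2\bigr)
    \le\E\bigl[e^{-p_0\Psi(\theta\bar\xi_1)^2/2}\bigm||\bar\xi_1|\ge c_0\bigr].
\]
By Lemma~\ref{lem:standard}(i) and a change of variables, it suffices to bound $\int_Ie^{-p_0\Psi^2/2}$ by $C/(Q\sqrt m)$ for every interval $I$ of length $1$.

For an interval $I'$ of length $2$, bound its indicator by a multiple of a Gaussian density to obtain
\[
    \int_{I'}\Bigl|\sum_je^{i\theta y_j}\Bigr|^2d\theta\le C\sum_{j,l}e^{-(y_j-y_l)^2/2}\le\frac{Cm^2}Q.
\]
Let $s_0=\sqrt{m/2}$. Where $\Psi\le s_0$, the integrand is at least $m^2/4$. Thus $I'\cap\{\Psi\le s_0\}$ has measure at most $C/Q$. Since $Q$ is large, $\Psi$ exceeds $s_0$ somewhere on $[0,1]$.

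Fix $0<s\le s_0$. For each integer $l\ge0$ with $(3l+1)s\le s_0$, choose $\theta_l\in[0,1]$ with $\Psi(\theta_l)=3ls$. There are at least $s_0/(4s)$ such $l$. By subadditivity, the translates of $I\cap\{\Psi\le s\}$ by the $\theta_l$ are disjoint and lie in $(I+[0,1])\cap\{\Psi\le s_0\}$. Hence $I\cap\{\Psi\le s\}$ has measure at most $Cs/(Q\sqrt m)$. Integrating over the level sets gives
\[
    \int_Ie^{-p_0\Psi^2/2}\le\frac C{Q\sqrt m}+e^{-p_0m/4}.
\]
The hypothesis forces $Q\le m$, so the second term is absorbed by the first.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AVZ} P.~Abdalla, R.~Vershynin, and G.~Zou. Feasibility correction in linear programs. arXiv:2609.36192, 2026.
\bibitem{AKS} I.~Adler, R.~M. Karp, and R.~Shamir. A simplex variant solving an $m\times d$ linear program in $O(\min(m^2,d^2))$ expected number of pivot steps. \emph{J. Complexity} 3, 1987.
\bibitem{AZ} N.~Amenta and G.~M. Ziegler. Deformed products and maximal shadows of polytopes. \emph{Contemp. Math.} 223, 1999.
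\bibitem{BBHK} E.~Bach, A.~E. Black, S.~Huiberts, and S.~Kafer. Beyond smoothed analysis: analyzing the simplex method by the book. arXiv:2510.21613, 2025.
\bibitem{BH} E.~Bach and S.~Huiberts. Optimal smoothed analysis of the simplex method. FOCS 2025; arXiv:2504.04197.
\bibitem{BOT} M.~Bakhshi, J.~Ostrowski, and K.~Tikhomirov. On the optimal objective value of random linear programs. arXiv:2401.17530, 2024.
\bibitem{Bla} A.~E. Black. Exponential lower bounds for many pivot rules for the simplex method. \emph{Math. Program.}, 2026.
\bibitem{BEHW} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~K. Warmuth. Learnability and the Vapnik--Chervonenkis dimension. \emph{J. ACM} 36, 1989.
\bibitem{Bor} K.~H. Borgwardt. \emph{The Simplex Method: A Probabilistic Analysis}. Springer, 1987.
\bibitem{CS} K.~L. Clarkson and P.~W. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.} 4, 1989.
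\bibitem{DHa} D.~Dadush and N.~H\"ahnle. On the shadow simplex method for curved polyhedra. \emph{Discrete Comput. Geom.} 56, 2016.
\bibitem{DH} D.~Dadush and S.~Huiberts. A friendly smoothed analysis of the simplex method. \emph{SIAM J. Comput.} 49, 2020.
\bibitem{Ess} C.-G. Esseen. On the Kolmogorov--Rogozin inequality for the concentration function. \emph{Z. Wahrsch. Verw. Gebiete} 5, 1966.
\bibitem{Hal} G.~Hal\'asz. Estimates for the concentration function of combinatorial number theory and probability. \emph{Period. Math. Hungar.} 8, 1977.
\bibitem{HLZ} S.~Huiberts, Y.~T. Lee, and X.~Zhang. Upper and lower bounds on the smoothed complexity of the simplex method. \emph{TheoretiCS}, 2025.
\bibitem{KS} J.~A. Kelner and D.~A. Spielman. A randomized polynomial-time simplex algorithm for linear programming. STOC 2006.
\bibitem{KM} T.~Kitahara and S.~Mizuno. A bound for the number of different basic solutions generated by the simplex method. \emph{Math. Program.} 137, 2013.
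\bibitem{KC} A.~K. Kuchibhotla and A.~Chakrabortty. Moving beyond sub-Gaussianity in high-dimensional statistics: applications in covariance estimation and linear regression. \emph{Inf. Inference} 11, 2022.
\bibitem{Liv} G.~V. Livshyts. The smallest singular value of heavy-tailed not necessarily i.i.d.\ random matrices via random rounding. \emph{J. Anal. Math.} 145, 2021.
\bibitem{RV} M.~Rudelson and R.~Vershynin. The Littlewood--Offord problem and invertibility of random matrices. \emph{Adv. Math.} 218, 2008.
\bibitem{ST} D.~A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time. \emph{J. ACM} 51, 2004.
\bibitem{TV} T.~Tao and V.~Vu. The condition number of a randomly perturbed matrix. STOC 2007.
\bibitem{Tik} K.~Tikhomirov. Singularity of random Bernoulli matrices. \emph{Ann. of Math.} 191, 2020.
\bibitem{Ver} R.~Vershynin. Beyond Hirsch conjecture: walks on random polytopes and smoothed complexity of the simplex method. \emph{SIAM J. Comput.} 39, 2009.
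\end{thebibliography}

\end{document}
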